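\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tr}{\mathsf{T}}

\begin{document}

\title[Hadamard matrices with a bounded power of two]{On the Existence of Hadamard Matrices with a Bounded Power of Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hadamard Conjecture predicts a Hadamard matrix of order $4k$ for every $k$. The asymptotic existence theorems supply one of order $2^tk$, with an exponent $t$ that grows with $k$. De Launey showed that $t\leq2+\epsilon\log_2k$ suffices for a positive proportion of the odd numbers $k$. We show that $t=51$ suffices for almost all $k$. In particular, the orders of Hadamard matrices have positive lower density, and the conjecture holds at order $4q$ for a positive proportion of the primes $q$. The proof combines a construction of Miyamoto with a new multiplication theorem, in which any large Hadamard order can take the place of the large power of two.
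\end{abstract}

\keywords{Hadamard matrices, asymptotic existence, weighing matrices, complementary sequences, smooth numbers.}

\maketitle

\section{Overview}
Call $n$ a \emph{Hadamard order} if there is a Hadamard matrix of order $n$. For odd $k>1$, let $t(k)$ be the least $t$ for which $2^tk$ is a Hadamard order. The Hadamard Conjecture says that $t(k)=2$. Seberry \cite{Sebe76} proved that $t(k)=O(\log k)$, and the constant was lowered in a series of papers, including \cite{Crai95,CrHoKh97,DuJi24}. De Launey \cite{deLa09} proved that, for each $\epsilon>0$, a positive proportion of the odd $k$ satisfy $t(k)\leq2+\epsilon\log_2k$. It is now known that $t(k)=o(\log k)$ for all $k$ (see \cite{Mark26} and \cite[Section~3]{Youn26}). Kolpakov \cite{Kolp26} claims the much stronger bound $t(k)\leq2^{O(3^{\log^*k})}$, where $\log^*$ is the iterated logarithm.

All these bounds tend to infinity with $k$, so none of them shows that the Hadamard orders have positive density. The lower bound recorded in the recent survey \cite[Section~5.5]{EKLO26} for the number of Hadamard orders up to $x$ is that of de Launey and Gordon \cite{deGo10}, which has the form $x(\log x)^{-1+o(1)}$. We prove that a fixed exponent serves for almost all $k$.

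\begin{theorem}\label{MainThm}
There is an absolute constant $\delta>0$ such that the number of positive integers $k\leq x$ for which $2^{51}k$ is not a Hadamard order is $O(x/(\log x)^{\delta})$.
\end{theorem}

Thus $t(k)\leq51$ for almost all odd $k$, and there are at least $(2^{-51}-o(1))x$ Hadamard orders up to $x$. The main step is a multiplication theorem which places no arithmetic condition on the multiplier.

\begin{theorem}\label{ProductThm}
There is a constant $m_0$ with the following property. If $m\geq m_0$ is an integer and $h\geq\exp((\log m)^{2/3})$ is a Hadamard order, then $2^{49}hm$ is a Hadamard order.
\end{theorem}

Call a prime $q$ \emph{good} if $4q$ is a Hadamard order. By Theorem~\ref{ProductThm}, $2^{51}k$ is a Hadamard order whenever $k$ has a good prime factor of suitable size. In the other direction, Miyamoto \cite{Miya91} showed that a prime $q\equiv1\pmod4$ is good whenever $q-1$ is a Hadamard order. So good primes produce Hadamard orders, and these produce larger good primes. We show that this process sustains itself. The outcome is the following theorem, from which Theorem~\ref{MainThm} follows by a sieve.

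\begin{theorem}\label{PrimeThm}
Among the primes $q\leq x$ with $q\equiv1\pmod{2^{51}}$, all but $o(x/\log x)$ are good.
\end{theorem}

\begin{remark}
1. Turyn \cite{Tury84} showed that $4\cdot9^j$ is always a Hadamard order. Hence, for every large $m$, there is a Hadamard matrix of order $2^{51}9^jm$ for all $j\geq(\log m)^{2/3}$. The growing power of two in Seberry's theorem can therefore be traded for a power of three.\newline
2. Several devices below are borrowed. Multiplying a sparse weighing matrix by Hadamard blocks is a case of Craigen's weaving \cite{CraiWeave}. What we call codes are the complete complementary codes of \cite{SuHa88}, and the way they are multiplied is standard. Lemma~\ref{DyadicLemma} is an aperiodic version of the signed group construction of \cite{Crai95}; compare \cite[Section~3]{Youn26}. We know \cite{Kolp26} and \cite{Mark26} only through the accounts in \cite{Skew26,Youn26}, and use neither. The shape of Kolpakov's bound suggests that sums of three smooth numbers may appear in his work too, and we claim no priority for that idea.
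\end{remark}

Our results fall short of a bound for $t(k)$ that is uniform in \emph{all} $k$, which is Problem~13 of \cite{EKLO26}. The obstacle is that Theorem~\ref{ProductThm} needs a large divisor which is already under control. For example, we obtain no such bound when $k$ is a general prime congruent to $3$ modulo $4$. We have not tried to minimize the exponent $51$, but the method does not reach the conjectured value $2$ for almost all $k$.

Section~\ref{ProductSection} proves Theorem~\ref{ProductThm}, assuming two lemmas which construct matrices. Section~\ref{DensitySection} deduces Theorems~\ref{PrimeThm} and~\ref{MainThm}. The two lemmas are proved in Sections~\ref{DyadicSection} and~\ref{SumSection}.

\section{Proof of Theorem~\ref{ProductThm}}\label{ProductSection}
For a matrix $M(z)$ of real Laurent polynomials, put $M^*=M(z^{-1})^\tr$. We use three kinds of matrices.

A \emph{weighing matrix} of weight $w$ is a square $(0,\pm1)$-matrix $W$ with $WW^\tr=wI$. We say that $W$ has \emph{depth} $d$ if its columns can be split into $w$ classes of size $d$ so that every row has exactly one non-zero entry in each class. Let $\cD(w)$ be the set of depths which occur for weight $w$.

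Let $\cE(w)$ be the set of positive integers $D$ for which there is a $D\times D$ matrix
\[
K=\sum_{i=0}^{w-1}K_iz^i\qquad\text{with}\qquad KK^*=wI,
\]
where each $K_i$ is a $(0,\pm1)$-matrix having exactly one non-zero entry in every row.

A \emph{code} of size $d$ and length $\ell$ is a $d\times d$ matrix $M=\sum_{i=0}^{\ell-1}M_iz^i$ such that every $M_i$ is a $(\pm1)$-matrix and $MM^*=d\ell I$. Its \emph{weight} is $d\ell$. A Hadamard matrix is a code of length $1$.

\begin{lemma}\label{BasicLemma}
\begin{enumerate}[(i)]
\item If $\cD(w)$ or $\cE(w)$ contains $A$ and $B$, then it contains every multiple of $\gcd(A,B)$ which is at least $AB$.
\item If $d\in\cD(w)$ is a Hadamard order, then so is $wd$. If $D\in\cE(w)$ is a Hadamard order, then there is a code of size $D$ and length $w$.
\item $\cE(w)\subseteq\cD(w)\subseteq\cD(2w)$, and $wd\in\cE(w)$ for all $d\in\cD(w)$.
\item $\cE(w)\cap\cE(w')\subseteq\cE(ww')$, and $\cE(2)$ contains every positive even integer.
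\end{enumerate}
\end{lemma}
\begin{proof}
Direct sums show that both sets are closed under addition, which gives (i). For (ii), order the columns of $W$ by classes and form $W(I_w\otimes H)$, or form $KH$, where $H$ is a Hadamard matrix of the given order.

For (iii), let $R$ be the cyclic shift matrix of order $w$. Then $\sum_iK_i\otimes R^i$ has weight $w$ and depth $D$, the class of a column being its second coordinate. The Kronecker product with a Hadamard matrix of order $2$ doubles the weight and preserves the depth. Multiplying the columns in the $i$th class of $W$ by $z^i$, for $0\leq i<w$, shows that $wd\in\cE(w)$.

For (iv), use $K(z)K'(z^w)$, and direct sums of copies of $\left(\begin{smallmatrix}1&z\\1&-z\end{smallmatrix}\right)$.
\end{proof}

By parts (i) and (ii), it is enough to find two fairly small depths for the same weight whose greatest common divisor is a bounded power of two. They will come from the next two lemmas, whose proofs are postponed.

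\begin{lemma}\label{DyadicLemma}
For every $\ell\geq1$, the set $\cE(4\ell)$ contains a power of two which is at most $4\ell^2$.
\end{lemma}

\begin{lemma}\label{SumLemma}
Suppose there are $s\geq1$ codes, of sizes $d_1,\dots,d_s$, whose weights add up to $u$. Then $2d_1\cdots d_s\in\cD(2^su)$.
\end{lemma}

Recall that $p+1$ is a Hadamard order for every prime $p\equiv3\pmod4$ \cite{Pale33}. An integer is \emph{$y$-smooth} if it has no prime factor exceeding $y$. Besides the Prime Number Theorem for arithmetic progressions, we need three classical results.
\begin{enumerate}[(A)]
\item Every sufficiently large $N\equiv1\pmod8$ is a sum of three primes congruent to $3$ modulo $8$. This is Vinogradov's theorem for progressions \cite{Ayou53}.
\item Every sufficiently large $N$ is a sum of three positive integers which are $\exp(C\sqrt{\log N\log\log N})$-smooth, where $C$ is an absolute constant (Balog and S\'ark\"ozy \cite{BaSa84}).
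\item Every reduced residue class modulo $n\geq2$ contains a prime of size $n^{O(1)}$ (Linnik; see \cite[Chapter~18]{IwKo04}).
\end{enumerate}
By (A), every sufficiently large $r\equiv4\pmod8$ can be written as
\begin{equation}\label{ThreeOrders}
r=h_1+h_2+h_3,\qquad\text{with Hadamard orders }h_i\equiv4\pmod8.
\end{equation}

\begin{lemma}\label{FactorLemma}
For every sufficiently large odd $u$, the set $\cE(32u)$ contains every multiple of $2^{12}$ which is at least $2^{20}u^6$.
\end{lemma}
\begin{proof}
Apply (\ref{ThreeOrders}) to $r=4u$. Lemma~\ref{SumLemma} gives $2h_1h_2h_3\in\cD(32u)$, so $A=64uh_1h_2h_3$ lies in $\cE(32u)$ by Lemma~\ref{BasicLemma}(iii). The number $A$ is an odd multiple of $2^{12}$, and $A\leq2^{12}u^4$. By Lemma~\ref{DyadicLemma}, $\cE(32u)$ also contains a power of two $B\leq2^8u^2$. Now apply Lemma~\ref{BasicLemma}(i).
\end{proof}

This lemma gives a single size which serves for many different factors at once. We can therefore multiply many factors together without increasing the size.

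\begin{lemma}\label{DepthLemma}
There is a constant $v_0$ such that, for every odd $v\geq v_0$, the set $\cD(2^8v)$ contains every multiple of $2^{43}$ which is at least $\exp((\log v)^{2/3})$.
\end{lemma}
\begin{proof}
Take $v$ large, and put
\[
y=\exp((\log v)^{3/5}),\qquad F=\lfloor(\log v)^{2/5}\rfloor+2.
\]
Then $32^F\leq y$. Let $Q$ be an odd integer and $D$ a Hadamard order, with
\begin{equation}\label{QDChoice}
y\leq Q\leq2y,\qquad y^{13}\leq D\leq y^{14},\qquad 2^{12}\mid D.
\end{equation}
Put $g=32^FQD$, so that $g\leq2y^{16}$.

We first show that, for every $y$-smooth positive integer $n\leq4v$, there is a code of size $D$ and weight $gn$. Multiply the odd prime factors of $n$ together one at a time, setting the product aside and starting again whenever it reaches $y$. At most $F-1$ products are set aside, each in $[y,y^2)$. The remaining product is less than $y$, and we multiply it by $Q$. Thus $Qn$ is a power of two times at most $F$ odd integers $u_i\in[y,2y^2]$. Since $D\geq2^{20}(2y^2)^6$, Lemma~\ref{FactorLemma} gives $D\in\cE(32u_i)$ for all $i$. Hence $D\in\cE(32^FQn)$ by Lemma~\ref{BasicLemma}(iv), and Lemma~\ref{BasicLemma}(ii) gives the code.

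Next, suppose that
\[
r=h_1+\dots+h_a\leq v,\qquad r\equiv4v\pmod g,
\]
where $1\leq a\leq3$ and the $h_i$ are Hadamard orders. The integer $(4v-r)/g$ is large and at most $4v$. By (B), it is a sum of three $y$-smooth positive integers. So there are three codes of size $D$ whose weights add up to $4v-r$. Apply Lemma~\ref{SumLemma} to these codes together with Hadamard matrices of orders $h_1,\dots,h_a$. We obtain
\begin{equation}\label{DepthEqn}
2D^3h_1\cdots h_a\in\cD(2^{3+a}\cdot4v)\subseteq\cD(2^8v).
\end{equation}
We use (\ref{DepthEqn}) twice.

For the first use, let $Q$ be any odd integer in $[y,2y]$. Let $D=2^{10}(p+1)$, where $p\equiv3\pmod8$ is a prime in $[y^{13},2y^{13}]$. Choose $r\in[g,2g)$ with $r\equiv4v\pmod g$. Then $r\equiv4\pmod8$, so (\ref{ThreeOrders}) applies. The exponent of $2$ in the resulting depth is $1+36+6=43$. Hence $\cD(2^8v)$ contains a number
\[
A=2^{43}b\leq y^{O(1)},\qquad b\text{ odd}.
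\]

For the second use, let $D$ be a power of two satisfying (\ref{QDChoice}). Let $Q$ be a prime in $[y,2y]$ which does not divide $(4v-1)b$. Such a prime exists because $(4v-1)b$ has only $O(\log v)$ prime factors. The new value of $g$ is a power of two times $Q$, so it is coprime to $(4v-1)b$. By (C), there is a prime $p\leq y^{O(1)}$ with
\[
p\equiv4v-1\pmod g,\qquad p\equiv1\pmod b.
\]
In particular $p\equiv3\pmod4$, so we may take $a=1$ and $r=h_1=p+1$. Then $B=2D^3(p+1)\leq y^{O(1)}$ lies in $\cD(2^8v)$, and $B$ is coprime to $b$.

Therefore $\gcd(A,B)$ divides $2^{43}$, and $AB\leq y^{O(1)}\leq\exp((\log v)^{2/3})$. The result follows from Lemma~\ref{BasicLemma}(i).
\end{proof}

We now prove Theorem~\ref{ProductThm}. Write $m=2^ev$ with $v$ odd. Suppose first that $v\geq v_0$. Since $h>2$, we have $4\mid h$. So $d=2^{41}h$ is a Hadamard order divisible by $2^{43}$, and $d\in\cD(2^8v)$ by Lemma~\ref{DepthLemma}. By Lemma~\ref{BasicLemma}(ii), $2^{49}hv$ is a Hadamard order, and hence so is $2^{49}hm$.

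Suppose instead that $v<v_0$. By Lemmas~\ref{DyadicLemma} and~\ref{BasicLemma}, $2^av$ is a Hadamard order for some $a$ with $2^a\leq16v_0^2$. If $m_0$ is large enough, then $e\geq a$. Thus $m$ is itself a Hadamard order, and a Kronecker product completes the proof.\qed

\section{Proof of Theorems~\ref{MainThm} and~\ref{PrimeThm}}\label{DensitySection}
We begin with Miyamoto's theorem \cite{Miya91}, and include a short proof.

\begin{lemma}\label{MiyamotoLemma}
If $q\equiv1\pmod4$ is prime and $q-1$ is a Hadamard order, then $q$ is good.
\end{lemma}
\begin{proof}
Let $H$ be a Hadamard matrix of order $q-1$. Let $C$ be Paley's conference matrix \cite{Pale33}, a weighing matrix of weight $q$ with zero diagonal, indexed by $\{\infty_1,\infty_2,1,\dots,q-1\}$. Then
\[
N=C\oplus C\oplus V,\qquad\text{where}\quad V=\begin{pmatrix}I&H\\-H^\tr&I\end{pmatrix},
\]
is a weighing matrix of order $4q$ and weight $q$.

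For $c=1,2$ and $1\leq i<q$, pair row $i$ of the $c$th copy of $C$ with row $i$ of the $c$th block row of $V$. Pair the columns in the same way. For $a=1,2$, pair the two rows labelled $\infty_a$, and pair column $\infty_a$ of the first copy with column $\infty_{3-a}$ of the second. Each pair of rows now meets each pair of columns in exactly one non-zero entry. Reorder $N$ so that the pairs are consecutive, and let $H_2$ be a Hadamard matrix of order $2$. Then $(I\otimes H_2)N(I\otimes H_2)$ is a Hadamard matrix.
\end{proof}

Put $M=2^{51}$. Let $x$ be large, and write $L=\log x$. Let $\Pi$ be the number of primes in $(x,2x]$, and let $\Pi(d)$ be the number of these which are congruent to $1$ modulo $d$. The Bombieri--Vinogradov theorem \cite[Chapter~17]{IwKo04} gives
\begin{equation}\label{BV}
\sum_{d\leq x^{9/20}}\Bigl|\Pi(d)-\frac{\Pi}{\phi(d)}\Bigr|\ll\frac{x}{L^{10}}.
\end{equation}
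Put $P(x)=\Pi/\phi(M)\sim2^{-50}x/L$. Define $\lambda(x)$ so that $\lambda(x)P(x)$ is the number of good primes $q\in(x,2x]$ with $q\equiv1\pmod M$. Since $\Pi(M)\sim P(x)$, Theorem~\ref{PrimeThm} will follow once we show that $\lambda(x)\to1$. Paley's matrices give a weak first estimate.

\begin{lemma}\label{SeedLemma}
For all sufficiently large $x$, we have $\lambda(x)\gg L^{-6}$.
\end{lemma}
\begin{proof}
Consider pairs of primes $(p,q)$ with
\[
p\in(x^{1/5},2x^{1/5}],\quad p\equiv3\pmod4,\quad q\in(x,2x],\quad 2^{49}(p+1)\mid q-1.
\]
For such a pair $q\equiv1\pmod M$. Theorem~\ref{ProductThm}, with $h=p+1$, shows that $q-1$ is a Hadamard order, so $q$ is good. The sum of $1/(p+1)$ over the primes $p$ in question is $\gg1/L$. Hence, by (\ref{BV}), there are $\gg x/L^2$ pairs.

Each $q$ occurs in at most $\tau(q-1)$ pairs, where $\tau$ is the divisor function, and $\sum_{n\leq2x}\tau(n)^2\ll xL^3$. By the Cauchy--Schwarz inequality, $\gg x/L^7$ different primes $q$ occur.
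\end{proof}

Let $\cG(x)$ be the set of good primes $r$ with $\exp(L^{2/3})<r\leq x^{1/5}$, and put
\[
\sigma(x)=\sum_{r\in\cG(x)}\frac1{r-1}.
\]
Theorem~\ref{ProductThm}, with $h=4r$ and $m=k/r$, has the following consequence for large $x$:
\begin{equation}\label{GoodFactor}
\begin{minipage}{0.8\textwidth}
if $x^{1/2}\leq k\leq x$ and $k$ has a prime factor $r\in\cG(x)$, then $Mk$ is a Hadamard order.
\end{minipage}
\end{equation}
Let $\lambda_*(x)$ be the minimum of $\lambda(2^j)$ over the integers $j$ with $\exp(L^{2/3})\leq2^j\leq x^{1/5}/2$.

\begin{lemma}\label{FeedbackLemma}
For all sufficiently large $x$,
\[
\sigma(x)\geq2^{-53}\lambda_*(x)\log L\qquad\text{and}\qquad\lambda(x)\geq(1-o(1))\frac{\sigma(x)}{1+\sigma(x)}.
\]
\end{lemma}
\begin{proof}
For each $j$ in the definition of $\lambda_*(x)$, the good primes in $(2^j,2^{j+1}]$ contribute to $\sigma(x)$ at least
\[
\frac{\lambda(2^j)P(2^j)}{2^{j+1}}\geq(1-o(1))\frac{\lambda_*(x)}{2^{51}j\log2}.
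\]
The sum of $1/j$ over this range is $(\frac13+o(1))\log L$. Since $3\log2<4$, the first inequality follows. With Lemma~\ref{SeedLemma}, it shows that $\sigma=\sigma(x)\geq L^{-6}$ for large $x$.

For a prime $q\in(x,2x]$ with $q\equiv1\pmod M$, let $\nu(q)$ be the number of $r\in\cG(x)$ dividing $q-1$. If $\nu(q)>0$, then $q$ is good, by (\ref{GoodFactor}) with $k=(q-1)/M$ and Lemma~\ref{MiyamotoLemma}. Apply (\ref{BV}) to the moduli $Mr$ and $Mrr'$, where $r$ and $r'$ are distinct elements of $\cG(x)$. This gives
\begin{align*}
\sum_q\nu(q)&=P(x)\bigl(\sigma+O(L^{-9})\bigr),\\
\sum_q\nu(q)^2&\leq P(x)\bigl(\sigma+\sigma^2+O(L^{-9})\bigr).
\end{align*}
Both error terms are $o(\sigma)$. The second inequality now follows from the Cauchy--Schwarz inequality.
\end{proof}

We now prove Theorem~\ref{PrimeThm}. For large $x$, Lemma~\ref{FeedbackLemma} gives $\sigma(x)\geq4\lambda_*(x)$, and hence
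\begin{equation}\label{Recursion}
\lambda(x)\geq\frac12\cdot\frac{4\lambda_*(x)}{1+4\lambda_*(x)}\geq\min\Bigl\{\lambda_*(x),\frac14\Bigr\}.
\end{equation}
By Lemma~\ref{SeedLemma}, there is a $j_0$ with $\lambda(2^j)>0$ for all $j\geq j_0$. Choose $J_0>j_0$ so that, for every $J\geq J_0$, the inequality (\ref{Recursion}) holds at $x=2^J$, and the definition of $\lambda_*(2^J)$ involves only indices $j_0\leq j<J$. Induction on $J$ shows that
\[
\lambda(2^J)\geq\min\Bigl\{\frac14,\ \min_{j_0\leq j<J_0}\lambda(2^j)\Bigr\}>0\qquad\text{for all }J\geq j_0.
\]
So $\lambda_*(x)$ is bounded away from zero for large $x$. The first inequality of Lemma~\ref{FeedbackLemma} now gives $\sigma(x)\to\infty$, and the second gives $\lambda(x)\to1$. This proves Theorem~\ref{PrimeThm}.\qed

\medskip
To prove Theorem~\ref{MainThm}, note that $\lambda_*(x)\to1$. Hence $\sigma(x)\geq\delta\log L$ for large $x$, with $\delta=2^{-54}$. By Brun's upper bound sieve \cite[Theorem~2.2]{HaRi74}, the number of $k\leq x$ with no prime factor in $\cG(x)$ is
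\[
\ll x\prod_{r\in\cG(x)}\Bigl(1-\frac1r\Bigr)\ll xe^{-\sigma(x)}\leq\frac{x}{(\log x)^\delta}.
\]
By (\ref{GoodFactor}), $Mk$ is a Hadamard order for all other $k\in[x^{1/2},x]$.\qed

\section{Proof of Lemma~\ref{DyadicLemma}}\label{DyadicSection}
Put
\[
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad Y=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
For $1\leq j\leq s$, define signed permutation matrices of order $2^s$ by
\begin{equation}\label{Clifford}
X_j=Z^{\otimes(j-1)}\otimes X\otimes I_{2^{s-j}},\qquad Y_j=Z^{\otimes(j-1)}\otimes Y\otimes I_{2^{s-j}}.
\end{equation}
These $2s$ matrices anticommute in pairs. Each $X_j$ is symmetric with $X_j^2=I$, and each $Y_j$ is skew-symmetric with $Y_j^2=-I$.

Golay's doubling $(f,f')\mapsto(f+z^nf',\,f-z^nf')$, where $n$ is the current length, starts from $(1,1)$ and gives a pair of polynomials with $2^i$ coefficients $\pm1$ each and $ff^*+f'f'^*=2^{i+1}$, for every $i\geq0$. Take such a pair for each term $2^{i+1}$ in the binary expansion of $\ell$, together with the polynomial $1$ if $\ell$ is odd. We obtain polynomials $f_1,\dots,f_s$ with coefficients $\pm1$, having $\ell$ coefficients in all, such that
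\[
\sum_jf_jf_j^*=\ell,\qquad s\leq2\log_2\ell+1.
\]
Put $g_j=z^{e_j}f_j(z^2)$, choosing the $e_j$ so that the exponents occurring in $g_1,\dots,g_s$ partition $\{1,3,\dots,2\ell-1\}$. Define
\[
A=\sum_j(g_j+g_j^*)X_j,\qquad B=\sum_j(g_j-g_j^*)Y_j.
\]
Then $A^*=A$, $B^*=B$, $AB=-BA$, and
\[
A^2+B^2=\sum_j\bigl((g_j+g_j^*)^2-(g_j-g_j^*)^2\bigr)I=4\ell I.
\]
In both $A$ and $B$, the coefficient of $z^e$ is a signed permutation matrix when $e$ is odd and $|e|<2\ell$, and is zero otherwise. Therefore
\[
K=z^{2\ell-1}\begin{pmatrix}A&zB\\B&zA\end{pmatrix}
\]
satisfies $KK^*=4\ell I$. Its exponents are $0,1,\dots,4\ell-1$, and each of the corresponding coefficients has exactly one non-zero entry, equal to $\pm1$, in every row. So $2^{s+1}\in\cE(4\ell)$, and $2^{s+1}\leq4\ell^2$.\qed

\section{Proof of Lemma~\ref{SumLemma}}\label{SumSection}
We place the codes in an anticommuting array, and then shift its rows and columns so that the rows fit together in groups of $2^s$.

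Let the code $M_j$ have size $d_j$, length $\ell_j$ and weight $u_j=d_j\ell_j$. For the moment we allow half-integer powers of $z$. Split $\{\frac12,\frac32,\dots,u-\frac12\}$ into consecutive runs $I_1,\dots,I_s$ with $|I_j|=u_j$. For $\eta=\pm1$, let $\gamma_{j,\eta}$ be the least element of $\eta I_j$, and put
\[
N_{j,\eta}=z^{\gamma_{j,\eta}}\,I_{d_1}\otimes\dots\otimes M_j\otimes\dots\otimes I_{d_s}.
\]
Its rows and columns are indexed by the vectors $a=(a_1,\dots,a_s)$ with $0\leq a_i<d_i$. Since $M_j$ is square, $N_{j,\eta}N_{j,\eta}^*=N_{j,\eta}^*N_{j,\eta}=u_jI$. For $i\neq j$, the matrix $N_{i,\eta}$ commutes with $N_{j,\eta}$ and with $N_{j,\eta}^*$.

With the notation of (\ref{Clifford}), put $E_j=(X_j+Y_j)/2$, and index its rows and columns by $\{0,1\}^s$. Its $(b,c)$ entry is $\pm1$ if $b_j=0$, $c_j=1$ and $b_i=c_i$ for all $i\neq j$, and is zero otherwise. We have $E_j^2=0$ and $E_jE_j^\tr+E_j^\tr E_j=I$. For $i\neq j$, the matrix $E_i$ anticommutes with $E_j$ and with $E_j^\tr$. It follows that
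\[
S_\eta=\sum_{j=1}^s\bigl(E_j\otimes N_{j,\eta}+E_j^\tr\otimes N_{j,\eta}^*\bigr)
\]
satisfies $S_\eta S_\eta^*=S_\eta^2=uI$.

Keep only the rows $(b,a)$ of $S_\eta$ for which $\sum b_i$ is even, and the columns $(c,a')$ for which $\sum c_i$ is odd. This leaves a square matrix, and discards no non-zero entry from the rows that are kept. Multiply row $(b,a)$ and column $(c,a')$ by
\[
z^{-\sum_ib_i\ell_ia_i}\qquad\text{and}\qquad z^{\sum_i(2c_i-1)\ell_ia_i'}
\]
respectively. The resulting matrix $T_\eta$ satisfies $T_\eta T_\eta^*=uI$.

Fix $a$ and $c$, and put $\theta=\sum_i(c_i-1)\ell_ia_i$. Row $(b,a)$ of $T_\eta$ vanishes on the columns $(c,\cdot)$ unless $b$ and $c$ differ in exactly one coordinate, say the $j$th. In that case its non-zero entries among these columns are those with $a_i'=a_i$ for all $i\neq j$. They come from $N_{j,\eta}$ if $c_j=1$, and from $N_{j,\eta}^*$ if $c_j=0$. Now
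\[
(2c_i-1)-b_i=c_i-1\quad(i\neq j),\qquad -b_j=c_j-1.
\]
So these entries consist of monomials with coefficients $\pm1$ and exponents
\[
\theta+(2c_j-1)(\gamma_{j,\eta}+e+\ell_ja_j'),\qquad0\leq e<\ell_j,\quad0\leq a_j'<d_j.
\]
These exponents run exactly once through $\theta+(2c_j-1)\eta I_j$. The number $\theta$ does not depend on $j$ or $\eta$. Hence, as $j$ and $\eta$ vary, each element of
\begin{equation}\label{Exponents}
\theta+\{\pm\tfrac12,\pm\tfrac32,\dots,\pm(u-\tfrac12)\}
\end{equation}
occurs exactly once.

The matrix $z^{1/2}(T_1\oplus T_{-1})$ has integer exponents. Replace $z$ in it by the cyclic shift matrix of order $2u$. We get an integer matrix $W$ with $WW^\tr=uI$, whose rows and columns are labelled $(\eta,b,a,x)$ and $(\eta,c,a',y)$, with $x,y\in\mathbb{Z}/2u\mathbb{Z}$. Group the rows according to $(a,x)$, and divide the columns into classes according to $(c,y)$. Each group has $2^s$ rows. There are $2^su$ classes, each of size $2d_1\cdots d_s$.

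After adding $\frac12$, the set (\ref{Exponents}) is a complete residue system modulo $2u$. So each group meets each class in exactly one non-zero entry, and that entry is $\pm1$. Multiply each group of rows on the left by a Sylvester Hadamard matrix of order $2^s$. The result is a weighing matrix of weight $2^su$ in which every row has exactly one non-zero entry in each class. Its depth is $2d_1\cdots d_s$.\qed

\end{document}
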